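\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\dif}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Bounded symbols and zeros of random functions]{Bounded symbols of truncated Toeplitz operators and zeros of random functions in model spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a conjecture of Baranov, Bessonov and Kapustin: every bounded truncated Toeplitz operator on a model space has a bounded symbol if and only if the inner function is one-component. We give optimal upper and lower bounds for the best constant, and we describe the Clark measures for which the $L^p$ embedding theorem holds when $1<p<2$. The proofs rest on the extremal problem that gives the first intensity of the zeros of the Gaussian analytic function of the space.
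\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
Let $\theta$ be a nonconstant inner function in the unit disc $\D$, and let $m$ be normalized Lebesgue measure on the circle $\T$. For $1\le p<\infty$, the model space generated by $\theta$ is
\[
K^p_\theta=\{f\in H^p:\ \theta\bar f\in zH^p\},
\]
with the norm of $L^p(m)$. The Hilbert space $K_\theta=K_\theta^2=H^2\ominus\theta H^2$ has the reproducing kernel
\[
k_\lambda(z)=\frac{1-\overline{\theta(\lambda)}\theta(z)}{1-\bar\lambda z}.
\]

The truncated Toeplitz operator $A_\varphi$ with symbol $\varphi\in L^2(m)$ sends $f\in K_\theta\cap H^\infty$ to the orthogonal projection of $\varphi f$ onto $K_\theta$. We write $\TT_\theta$ for the space of those $A_\varphi$ that extend boundedly to $K_\theta$. The following facts are due to Sarason \cite{Sar}.

\begin{lem}\label{sarason}
The space $\TT_\theta$ is norm closed and closed under taking adjoints. Moreover, $A_\varphi=0$ if and only if $\varphi\in\theta H^2+\overline{\theta H^2}$.
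\end{lem}

An operator therefore has many symbols, and Sarason asked whether every $A\in\TT_\theta$ has a bounded one. For the Paley--Wiener space this is a theorem of Rochberg \cite{Roc}. The first counterexamples were found by Baranov, Chalendar, Fricain, Mashreghi and Timotin \cite{BCFMT}. They showed that the answer is negative if the reproducing kernel at some point of $\T$ belongs to $L^2$ but not to $L^p$ for some $2<p<\infty$. This left the problem of deciding for which $\theta$ the answer is positive. The expected description involves a class introduced by Cohn \cite{Cohn}.

\begin{defn}
Put $\Omega_s=\{z\in\D:|\theta(z)|<s\}$. The function $\theta$ is \emph{one-component} if $\Omega_s$ is connected for some $s\in(0,1)$. We denote by $r(\theta)$ the infimum of these $s$, and set $r(\theta)=1$ if there are none.
\end{defn}

This class comes from embedding theorems. Let $\CC_p(\theta)$ be the set of finite positive measures $\mu$ on $\overline\D$ such that $K^p_\theta$ embeds boundedly in $L^p(\mu)$. Values on $\T$ are nontangential limits, which are required to exist $\mu$-almost everywhere (see \cite{Al95}). Following work of Cohn \cite{Cohn} and of Volberg and Treil \cite{VT}, Aleksandrov \cite{Al99} proved that $\theta$ is one-component if and only if the embedding class is the same for all exponents $0<p<\infty$.

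Baranov, Bessonov and Kapustin \cite{BBK} showed that three properties are equivalent:
\begin{itemize}
\item every $A\in\TT_\theta$ has a bounded symbol;
\item $\CC_1(\theta^2)=\CC_2(\theta^2)$;
\item every $f\in H^1$ with $\theta^2\bar f\in z^2H^1$ is a sum $\sum f_jg_j$, where $f_j,g_j\in K_\theta$ and $\sum\|f_j\|_2\|g_j\|_2<\infty$.
\end{itemize}
They concluded that these properties hold for one-component functions, and conjectured that they hold for no others. The conjecture is discussed in the survey \cite{CFT}, and a version for compact operators is studied in \cite{OL}. To our knowledge it has remained open.

Our approach comes from random functions. Let $\{e_n\}$ be an orthonormal basis of $K_\theta$ and let $\xi_n$ be independent standard complex Gaussian variables. The first intensity of the zeros of $\sum\xi_ne_n$, with respect to area, is $\rho_1(\lambda)=(4\pi)^{-1}\Delta\log k_\lambda(\lambda)$; see \cite{HKPV}. By Bergman's classical formula, this is the same as
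\begin{equation}\label{bergman}
\rho_1(\lambda)=\frac{\sup\{|h'(\lambda)|^2:\ h\in K_\theta,\ \|h\|_2\le1,\ h(\lambda)=0\}}{\pi\,k_\lambda(\lambda)}.
\end{equation}
We divide by the corresponding intensity for the whole of $H^2$, and call
\[
R(\lambda)=\pi(1-|\lambda|^2)^2\rho_1(\lambda)
\]
the \emph{relative intensity}.

Antezana, Marzo and Olsen \cite{AMO} studied the real zeros of Gaussian functions in de Branges spaces. They solved the boundary version of the extremal problem \eqref{bergman} in terms of the phase function, and showed that the first intensity determines the space. They also found that it is comparable to the derivative of the phase for locally doubling phases, which correspond to one-component functions. We take from their work the idea of solving this extremal problem explicitly and reading the structure of the space from its value. The new observation is that the extremal function, with its zero divided out, is small in $L^1$. This turns the intensity into a lower bound for symbols.

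\subsection{Results}
Our first theorem proves the conjecture.

\begin{thm}\label{main}
The following are equivalent.
\begin{itemize}
\item[(i)] Every $A\in\TT_\theta$ has a bounded symbol.
\item[(ii)] The function $\theta$ is one-component.
\item[(iii)] $R(\lambda)\to0$ as $|\theta(\lambda)|\to1$.
\item[(iv)] $\limsup_{|\theta(\lambda)|\to1}R(\lambda)<1$.
\end{itemize}
If they fail, then for any sequence $\tau_1\ge\tau_2\ge\dots>0$ there is a compact $A\in\TT_\theta$ with no bounded symbol whose $n$-th singular number is at most $\tau_n$ for all $n$.
\end{thm}

There is also a quantitative version. Let $C(\theta)\in[1,\infty]$ be the infimum of the constants $C$ such that every $A\in\TT_\theta$ has a symbol with $\|\varphi\|_\infty\le C\|A\|$.

\begin{thm}\label{quant}
Let $\theta$ be one-component and put $\eps=1-r(\theta)^2$. Then
\begin{equation}\label{twosided}
\frac{1}{2\eps\log(e/\eps)}\le C(\theta)\le\frac{C_0}{\eps},
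\end{equation}
where $C_0$ is an absolute constant. For every $0<\eps\le3/4$, each of the two bounds is attained, up to an absolute factor, by a finite Blaschke product.
\end{thm}

The finiteness of $C(\theta)$ is the result of \cite{BBK} quoted above. For the upper bound we follow the route of \cite{VT,Al99,BBK}, and what is new there is the optimal dependence on $\eps$.

\begin{example}
Let $\theta$ be a Blaschke product of degree $n\ge2$. By the Riemann--Hurwitz formula, $\Omega_s$ is connected exactly when it contains all $n-1$ critical points of $\theta$ in $\D$. So $r(\theta)$ is the largest modulus of a critical value, and this number determines $C(\theta)$ up to a logarithm, whatever the degree.
\end{example}

The same test functions show that any two exponents suffice in Aleksandrov's theorem.

\begin{thm}\label{embed}
Let $1\le p<q<\infty$. Then $\CC_q(\theta)\subset\CC_p(\theta)$ if and only if $\theta$ is one-component.
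\end{thm}

The point here is the range $p<2$, and especially $p=1$. The case $p\ge2$ needs only estimates of reproducing kernels in the spirit of \cite{Al99}. It is included for completeness, with no claim of priority.

The method can also be localized to one value $\alpha\in\T$. The Clark measure $\sigma_\alpha$ is the singular measure on $\T$ defined by
\begin{equation}\label{clark}
H(z):=\frac{\alpha+\theta(z)}{\alpha-\theta(z)}=\int_\T\frac{\zeta+z}{\zeta-z}\dif\sigma_\alpha(\zeta)+ic_\alpha,\qquad c_\alpha\in\mathbb R.
\end{equation}
The function $\theta$ has nontangential limit $\alpha$ at $\sigma_\alpha$-almost every point, and $K_\theta$ embeds isometrically in $L^2(\sigma_\alpha)$; see \cite{CMR}. Aleksandrov \cite{Al89} showed that the $L^p$ embedding holds for $p>2$, while for $p<2$ it can hold only if $\sigma_\alpha$ is discrete. We obtain a necessary and sufficient condition.

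\begin{thm}\label{local}
Let $1<p<2$ and $\alpha\in\T$. The following are equivalent.
\begin{itemize}
\item[(a)] $\sigma_\alpha\in\CC_p(\theta)$.
\item[(b)] $\limsup_{\theta(\lambda)\to\alpha}R(\lambda)<1$.
\item[(c)] The measure $\sigma_\alpha$ consists of masses $w_n$ at distinct points $\zeta_n$, and
\[
\sup_{n\ne k}\frac{w_n}{|\zeta_n-\zeta_k|}<\infty,\qquad
\sup_n\Big|\sum_{k\ne n}\frac{w_k}{\zeta_k-\zeta_n}\Big|<\infty.
\]
\end{itemize}
In particular, (a) does not depend on $p\in(1,2)$, and it holds for every $\alpha\in\T$ if and only if $\theta$ is one-component.
\end{thm}

Condition (c) is a one-sided form of Bessonov's description \cite{Bes} of the Clark measures of one-component functions, in which each mass is comparable to both adjacent gaps.

\subsection{Structure of the paper}
Section 2 contains two computations of the first intensity and relates it to the sets $\Omega_s$. The examples in Section 3 show that \eqref{twosided} is sharp. Theorems \ref{main} and \ref{quant} are proved in Section 4, and Theorems \ref{embed} and \ref{local} in Section 5.

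\subsection{Notation}
By $X\lesssim X'$ we mean $X\le CX'$, and $X\simeq X'$ means that the reverse estimate also holds. Unless we say otherwise, $C$ depends only on the exponents $p,q$. The open disc with centre $\zeta$ and radius $t$ is $D(\zeta,t)$, and $I(\zeta,t)=\T\cap D(\zeta,t)$. For $\lambda\in\D$ we put
\[
a=\theta(\lambda),\qquad \delta=\delta(\lambda)=1-|a|^2,\qquad
\gamma=\gamma(\lambda)=\frac{(1-|\lambda|^2)\theta'(\lambda)}{1-|\theta(\lambda)|^2},
\]
\[
b_\lambda(z)=\frac{z-\lambda}{1-\bar\lambda z},\qquad
P_\lambda(\zeta)=\frac{1-|\lambda|^2}{|1-\bar\lambda\zeta|^2}.
\]
Thus $|\gamma|\le1$ is the factor by which $\theta$ multiplies hyperbolic length. Finally, $L(x)=x\log(e/x)$, which is increasing on $(0,1]$.

\section{The first intensity function}

\subsection{Computation using the Bergman metric}
Fix $\lambda\in\D$. One step of the Schur algorithm gives the function
\[
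\theta_\lambda=\frac1{b_\lambda}\,\frac{\theta-a}{1-\bar a\theta},
\]
which is analytic in $\D$ and satisfies $|\theta_\lambda|\le1$ and $\theta_\lambda(\lambda)=\gamma$. Our test function is
\begin{equation}\label{test}
f_\lambda=\frac{(1-\bar a\theta)(1-\bar\gamma\theta_\lambda)}{(1-\bar\lambda z)^2}
=\frac{(1-\bar a\theta)-\bar\gamma(\theta-a)/b_\lambda}{(1-\bar\lambda z)^2}.
\end{equation}
The formula for $R$ below is a familiar curvature computation, which also follows by differentiating $\log k_\lambda(\lambda)$. What we need is the extremal function.

\begin{prop}\label{extremal}
Both $f_\lambda$ and $zf_\lambda$ belong to $K_\theta\cap H^\infty$. The supremum in \eqref{bergman} is attained at a multiple of $(z-\lambda)f_\lambda$, and
\begin{equation}\label{value}
R(\lambda)=1-|\gamma|^2,\qquad f_\lambda(\lambda)=\frac{\delta\,R(\lambda)}{(1-|\lambda|^2)^2}.
\end{equation}
\end{prop}

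\begin{proof}
Clearly $f_\lambda\in H^\infty$. On $\T$ we have
\[
\theta\overline{f_\lambda}=\frac{(\theta-a)-\gamma b_\lambda(1-\bar a\theta)}{(1-\lambda\bar z)^2}
=z^2\,\frac{(1-\bar a\theta)\,b_\lambda\,(\theta_\lambda-\gamma)}{(z-\lambda)^2}.
\]
The last numerator vanishes to second order at $\lambda$. Hence $\theta\overline{f_\lambda}\in z^2H^\infty$, which is the first assertion.

Put $h_\lambda=(z-\lambda)f_\lambda\in K_\theta$. By \eqref{test}, $h_\lambda$ differs from $(b_\lambda+\bar\gamma a)/(1-\bar\lambda z)$ by an element of $\theta H^2$. So, for $h\in K_\theta$ with $h(\lambda)=0$,
\[
\langle h,h_\lambda\rangle=(h/b_\lambda)(\lambda)=(1-|\lambda|^2)h'(\lambda).
\]
It follows that a multiple of $h_\lambda$ is extremal, and that the supremum equals
\[
\frac{\|h_\lambda\|_2^2}{(1-|\lambda|^2)^2}=\frac{f_\lambda(\lambda)}{1-|\lambda|^2}=\frac{\delta(1-|\gamma|^2)}{(1-|\lambda|^2)^3}.
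\]
Since $k_\lambda(\lambda)=\delta/(1-|\lambda|^2)$, we obtain \eqref{value}.
\end{proof}

To estimate norms we use the function
\begin{equation}\label{Y}
Y(\zeta)=\frac{1-|\lambda|^2}{|1-\bar\lambda\zeta|}=|1+\bar\lambda b_\lambda(\zeta)|\le2,\qquad\zeta\in\T.
\end{equation}
For every real $u$ it satisfies
\begin{equation}\label{powers}
|1-\bar\lambda\zeta|^{-u}=(1-|\lambda|^2)^{1-u}\,Y^{u-2}P_\lambda .
\end{equation}

\begin{lem}\label{norms}
Let $M_p(\lambda)=\int|1-\bar a\theta|^pP_\lambda\dif m$. Then $M_1(\lambda)\le L(\delta)$, and $M_p(\lambda)\lesssim\delta$ for $1<p<\infty$. For $1\le p<\infty$,
\begin{equation}\label{fnorm}
\|f_\lambda\|_p^p\le2^{3p-2}(1-|\lambda|^2)^{1-2p}M_p(\lambda).
\end{equation}
\end{lem}

\begin{proof}
By L\"owner's lemma, $\theta$ carries the measure $P_\lambda\dif m$ to $P_a\dif m$. Therefore
\[
M_p(\lambda)=\delta\int|1-\bar a\zeta|^{p-2}\dif m(\zeta).
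\]
For $p>1$ the integral is bounded uniformly in $a$. For $p=1$, Parseval's identity shows that it equals $\sum_{n\ge0}c_n^2|a|^{2n}$, where $c_n=4^{-n}\binom{2n}{n}$. As $c_n^2\le1/n$ for $n\ge1$, the sum is at most $1+\log(1/\delta)$. Finally, \eqref{fnorm} follows from $|1-\bar\gamma\theta_\lambda|\le2$ together with \eqref{Y} and \eqref{powers}.
\end{proof}

\subsection{Computation using Clark measures}
In \cite[Section 2.2]{AMO}, the intensity is written as a sum over the nodes of an orthonormal basis of reproducing kernels. The counterpart at interior points says that $R(\lambda)$ is the variance of $b_\lambda$ with respect to a weighted Clark measure.

\begin{lem}\label{variance}
For $\alpha\in\T$, the measure $\dif\nu=\delta^{-1}|\alpha-a|^2P_\lambda\dif\sigma_\alpha$ has total mass one, and $|\int b_\lambda\dif\nu|=|\gamma|$.
\end{lem}

\begin{proof}
Taking real parts in \eqref{clark} gives $\int P_\lambda\dif\sigma_\alpha=\delta/|\alpha-a|^2$. Differentiating \eqref{clark} gives
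\[
\frac{\alpha(1-|\lambda|^2)\theta'(\lambda)}{(\alpha-a)^2}
=\int\frac{(1-|\lambda|^2)\zeta}{(\zeta-\lambda)^2}\dif\sigma_\alpha(\zeta)
=\int\overline{b_\lambda}\,P_\lambda\dif\sigma_\alpha .
\]
Now take absolute values.
\end{proof}

\subsection{The intensity and the level sets}
The next lemma is well known.

\begin{lem}\label{components}
Let $0<s<1$. Then $\inf_V|\theta|=0$ for every component $V$ of $\Omega_s$. Consequently, $\Omega_s$ is connected whenever $r(\theta)<s<1$.
\end{lem}

\begin{proof}
Suppose that $\inf_V|\theta|>0$. Let $v=\log(s/|\theta|)$ on $V$ and $v=0$ on $\D\setminus V$. Then $v$ is bounded and subharmonic, and its radial limits vanish almost everywhere. So $v\le0$, which is false on $V$. For the second assertion, take $s'<s$ with $\Omega_{s'}$ connected, and note that every component of $\Omega_s$ meets $\Omega_{s'}$.
\end{proof}

The following lemma produces points where the intensity is large. It is close to the description of one-component functions as covering maps over an annulus, for which see Ivrii and Urba\'nski \cite{IU}.

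\begin{lem}\label{level}
If $0<s<r(\theta)$, then $\sup\{R(\lambda):|\theta(\lambda)|>s\}=1$.
\end{lem}

\begin{proof}
Suppose not. By \eqref{value}, $|\gamma|\ge c>0$ on $U=\{|\theta|>s\}$, so $-\theta/\theta'$ is an analytic vector field on $U$. Along its trajectories $\theta(z(t))=e^{-t}\theta(z(0))$. Hence, for $t\ge0$,
\[
\frac{|\dot z(t)|}{1-|z(t)|^2}=\frac{|\theta(z(t))|}{|\gamma(z(t))|\,\delta(z(t))}\le\frac1{c\,\delta(z(0))}.
\]

Fix $s'\in(s,1)$, and let $|\theta(z)|\ge s'$. Up to the time $T(z)=\log(|\theta(z)|/s')$, the trajectory from $z$ stays in $\{|\theta|\ge s'\}$ and within a bounded hyperbolic distance of $z$. It thus stays in a compact subset of $U$, and so it exists on all of $[0,T(z)]$. Let $\Pi(z)$ be its endpoint, and put $\Pi(z)=z$ when $|\theta(z)|\le s'$.

Then $\Pi$ maps $\D$ continuously onto $\{|\theta|\le s'\}$, so this set is connected. For $s''\in(s,1)$, the set $\Omega_{s''}$ is an increasing union of such sets, and is connected too. Hence $r(\theta)\le s$, a contradiction.
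\end{proof}

\section{Examples}\label{examples}

By the Hahn--Banach theorem, an operator $A\in\TT_\theta$ has a symbol with $\|\varphi\|_\infty\le B$ if and only if
\begin{equation}\label{HB}
\Big|\sum_j\langle Af_j,g_j\rangle\Big|\le B\,\Big\|\sum_jf_j\bar g_j\Big\|_1
\end{equation}
for all finite families $f_j,g_j\in K_\theta$. We apply this to
\[
\theta(z)=\frac{z^n-r}{1-rz^n},\qquad n\ge2,\quad \tfrac12\le r<1,\quad\eps=1-r^2 .
\]
Here $\Omega_s$ is the preimage of a disc under $z^n$. It is connected exactly when that disc contains $0$, so $r(\theta)=r$.

The functions $\sqrt\eps\,z^j/(1-rz^n)$, $0\le j<n$, form an orthonormal basis of $K_\theta$. The sums $\sum f_j\bar g_j$ are therefore the functions $QW$, where $Q$ is a trigonometric polynomial of degree less than $n$ and
\[
W(e^{it})=\frac{\eps}{|1-re^{int}|^2}\simeq\frac{\eps}{\eps^2+\sin^2(nt/2)} .
\]
In this basis, $A_\varphi$ is the $n\times n$ Toeplitz matrix of $\varphi W$, and the left side of \eqref{HB} is $|\int\varphi QW\dif m|$.

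\subsection{Degree two}
Let $n=2$, $\|A_\varphi\|\le1$ and $Q=c_0+c_1\cos t+c_2\sin t$. The matrix entries of $A_\varphi$ have modulus at most one, so
\[
\Big|\int\varphi QW\dif m\Big|\le|c_0|+|c_1|+|c_2|.
\]
The weight $W$ is invariant under $t\mapsto-t$ and $t\mapsto\pi-t$. By symmetrization, the norm in $L^1(W\dif m)$ of each of the three terms of $Q$ is at most $\|QW\|_1$. Since
\[
\int W\dif m=1,\qquad\int|\cos t|\,W\dif m\simeq1,\qquad\int|\sin t|\,W\dif m\simeq L(\eps),
\]
we get $C(\theta)\lesssim1/L(\eps)$. So the lower bound in \eqref{twosided} cannot be improved.

\subsection{Large degree}
Let $n\ge1/\eps$ be even, and let $A$ have the symbol $\operatorname{sgn}(\sin t)/W$. Its matrix is the Toeplitz matrix of $\operatorname{sgn}(\sin t)$, so $\|A\|\le1$. Take
\[
Q=\sin t+\sin3t+\dots+\sin(n-1)t=\frac{\sin^2(nt/2)}{\sin t}.
\]
The left side of \eqref{HB} is $\frac2\pi\sum_{k\le n/2}(2k-1)^{-1}\simeq\log n$. On the other hand, $|\sin(nt/2)|\le n|\sin t|$, so
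\[
|Q|W\lesssim\min\Big(\frac{\eps}{|\sin t|},\frac{n^2|\sin t|}{\eps}\Big).
\]
Splitting the integral at $|\sin t|=\eps/n$ gives $\|QW\|_1\lesssim\eps\log(en/\eps)\lesssim\eps\log n$. Thus $C(\theta)\gtrsim1/\eps$, and the upper bound in \eqref{twosided} cannot be improved either.

\section{Proofs of Theorems \ref{main} and \ref{quant}}

Both theorems follow from three lemmas. The first is the link between symbols and the intensity. It concerns the rank one operators found by Sarason \cite{Sar}, which were also the test operators in \cite{BCFMT}.

\begin{lem}\label{rankone}
For $\lambda\in\D$, the operator $T_\lambda=A_{\theta/(z-\lambda)}$ has rank one, and each of its symbols $\varphi$ satisfies
\[
\|\varphi\|_\infty\ge\frac{R(\lambda)}{2L(\delta(\lambda))}\,\|T_\lambda\|.
\]
\end{lem}

\begin{proof}
For $f\in K_\theta$, write
\[
\frac{\theta f}{z-\lambda}=\theta\,\frac{f-f(\lambda)}{z-\lambda}+f(\lambda)\frac{\theta-a}{z-\lambda}+\frac{af(\lambda)}{z-\lambda}.
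\]
The three terms lie in $\theta H^2$, $K_\theta$ and $L^2\ominus H^2$, respectively, so $T_\lambda f$ is the middle one. As $|(\theta-a)/(z-\lambda)|=|k_\lambda|$ on $\T$, we have
\[
\|T_\lambda\|=\|k_\lambda\|_2^2=\frac{\delta}{1-|\lambda|^2}.
\]

Let $F=\bar\theta zf_\lambda$. For $g\in H^2$ we have $\int\theta gF\dif m=\int zgf_\lambda\dif m=0$. Since $zf_\lambda\in K_\theta$, we also have $\int\overline{\theta g}\,F\dif m=\langle zf_\lambda,\theta^2g\rangle=0$. By Lemma \ref{sarason}, the integral $\int\varphi F\dif m$ is then the same for all symbols $\varphi$ of $T_\lambda$. Its value is
\[
\int\frac{zf_\lambda}{z-\lambda}\dif m=f_\lambda(\lambda).
\]
Using \eqref{value} and Lemma \ref{norms}, we conclude that
\[
\|\varphi\|_\infty\,\frac{2L(\delta)}{1-|\lambda|^2}\ge\|\varphi\|_\infty\|f_\lambda\|_1\ge\frac{\delta R(\lambda)}{(1-|\lambda|^2)^2}.\qedhere
\]
\end{proof}

The other two lemmas give the upper bound. They amount to a proof of the embedding theorem of \cite{VT,Al99} with control of the constants. For $F\in L^1(m)$, let $G_F$ be the square of the Hardy--Littlewood maximal function of $|F|^{1/2}$. The maximal theorem gives $\|G_F\|_p\lesssim\|F\|_p$ for all $p\ge1$.

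\begin{lem}\label{pointwise}
Suppose that $\theta F$ and $\theta\bar F$ belong to $H^1$. Let $\zeta\in\T$ and $0<t\le1$ be such that $|\theta|\ge1/2$ on $\D\cap D(\zeta,t)$. Then $F$ extends analytically from $I(\zeta,t)$ to $D(\zeta,t)$, and
\[
|F(\zeta)|\lesssim G_F(\xi)\qquad\text{for all }\xi\in I(\zeta,t).
\]
\end{lem}

\begin{proof}
Put $\Phi=\theta F$ and $\Psi=\theta\bar F$. The reflection $z\mapsto1/\bar z$ maps $D(\zeta,t)\setminus\overline\D$ into $S=\D\cap D(\zeta,t)$, and $\theta$ continues analytically across $I(\zeta,t)$. Define $F=\Phi/\theta$ on $S$, and $F(z)=\overline{(\Psi/\theta)(1/\bar z)}$ on $D(\zeta,t)\setminus\overline\D$. Both functions converge radially to $F$ in $L^1$ on compact subarcs of $I(\zeta,t)$. By Morera's theorem they form one analytic function.

In $\D$, both $|\Phi|^{1/2}$ and $|\Psi|^{1/2}$ are bounded by the Poisson integral of $|F|^{1/2}$. We apply the area mean value inequality to $|F|^{1/2}$ on $D(\zeta,t)$ and reflect the outer part, where $|z|\le2$. This gives
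\[
|F(\zeta)|^{1/2}\lesssim\int_\T\Big(\frac1{t^2}\int_SP_z(\eta)\dif x\dif y\Big)|F(\eta)|^{1/2}\dif m(\eta),\qquad z=x+iy.
\]
If $|\eta-\zeta|\ge2t$, then $P_z(\eta)\le8t/|\eta-\zeta|^2$ on $S$. Otherwise we use $P_z(\eta)\le2/|z-\eta|$. In both cases the expression in brackets is
\[
\lesssim\frac{t}{(t+|\eta-\zeta|)^2}\le\frac{4t}{(t+|\eta-\xi|)^2}.
\]
The integral of $|F|^{1/2}$ against the last kernel is $\lesssim G_F(\xi)^{1/2}$.
\end{proof}

The lemma applies to every $F\in K_\theta^1$, and to every finite sum $\sum f_j\bar g_j$ with $f_j,g_j\in K_\theta$. For $\xi\in\T$, put $d(\xi)=\operatorname{dist}(\xi,\Omega_{1/2})$.

\begin{lem}\label{boxes}
Suppose that $|\theta(0)|<1/2\le s<1$ and that $\Omega_s$ is connected. Let $\mu\in\CC_2(\theta)$ be a measure on $\T$ with $\|f\|_{L^2(\mu)}\le\|f\|_2$ for all $f\in K_\theta$. Then
\[
\mu(I(\xi,t))\lesssim\frac t{1-s}\qquad\text{whenever }t>0\text{ and }t\ge d(\xi).
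\]
\end{lem}

\begin{proof}
We have $|k_\lambda|\ge(1-|\theta(\lambda)|)/|1-\bar\lambda z|$. Testing the embedding on $k_\lambda$ therefore gives
\begin{equation}\label{poisson}
\int P_\lambda\dif\mu\le\frac2{1-|\theta(\lambda)|}.
\end{equation}
With $\lambda=0$ we get $\mu(\T)\le4$, which settles the case $t\ge1/4$.

Let $t<1/4$ and $\lambda=(1-t)\xi$. Choose $w\in\Omega_{1/2}$ with $|w-\xi|<2t$, and join $0$ to $w$ by a polygonal arc $\Gamma\subset\Omega_s$. The diameter of $b_\lambda(\Gamma)$ is at least
\[
|b_\lambda(w)-b_\lambda(0)|=\frac{|w|(1-|\lambda|^2)}{|1-\bar\lambda w|}\ge\frac{t/2}{3t}=\frac16 .
\]
The harmonic measure at $0$ of a continuum $E\subset\D\setminus\{0\}$, relative to $\D\setminus E$, is at least an absolute constant times its diameter \cite{FRW}. By conformal invariance and the two constants theorem, $|\theta(\lambda)|\le s^c$ for an absolute $c\in(0,1]$. (If $\lambda\in\Gamma$, this is immediate.) Hence $1-|\theta(\lambda)|\ge c(1-s)$. Since $P_\lambda\ge1/(4t)$ on $I(\xi,t)$, the claim follows from \eqref{poisson}.
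\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
The lower bound is trivial if $r(\theta)=0$. Otherwise, Lemmas \ref{level} and \ref{rankone} give $C(\theta)\ge1/(2L(1-s^2))$ for $0<s<r(\theta)$, and we let $s\to r(\theta)$. Sharpness was shown in Section \ref{examples}, so only the upper bound remains.

If $\tau$ is an automorphism of $\D$, the unitary map $f\mapsto(f\circ\tau)\sqrt{\tau'}$ takes $K_\theta$ onto $K_{\theta\circ\tau}$ and transforms $A_\varphi$ into $A_{\varphi\circ\tau}$. So $C(\theta)$ and $r(\theta)$ are unchanged by composition with $\tau$, and we may assume that $|\theta(0)|<1/2$. Then $d\le1$ on $\T$.

Write $A\in\TT_\theta$ as $A_1+iA_2$ with $A_1,A_2$ self-adjoint, and add $\|A\|$ times the identity to each part. This reduces the problem to the case $A\ge0$, $\|A\|\le1$. By \cite[Theorem 2.1]{BBK}, a nonnegative $A\in\TT_\theta$ is represented by a measure $\mu\in\CC_2(\theta)$ on $\T$, in the sense that
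\[
\langle Af,g\rangle=\int f\bar g\dif\mu,\qquad f,g\in K_\theta.
\]
Fix $s$ with $\max(r(\theta),1/2)<s<1$. By Lemma \ref{components}, the hypotheses of Lemma \ref{boxes} hold. We claim that, for $F=\sum f_j\bar g_j$,
\begin{equation}\label{L1}
\int|F|\dif\mu\lesssim\frac{\|F\|_1}{1-s}.
\end{equation}

On the closed set $Z=\{d=0\}$, Lemma \ref{boxes} applies with every $t>0$. It follows that $\mu|_Z\lesssim m/(1-s)$, which takes care of the integral over $Z$.

For $\zeta\notin Z$, Lemma \ref{pointwise} shows that the $f_j$ and $g_j$ are analytic near $\zeta$, and that
\[
|F(\zeta)|\lesssim\frac1{d(\zeta)}\int_{I(\zeta,d(\zeta)/2)}G_F\dif m .
\]
The function $d$ is $1$-Lipschitz. So $|\xi-\zeta|<d(\zeta)/2$ implies $|\xi-\zeta|<d(\xi)\le2d(\zeta)$. By Fubini's theorem and Lemma \ref{boxes},
\[
\int_{\T\setminus Z}|F|\dif\mu\lesssim\int_{\T\setminus Z}G_F(\xi)\,\frac{\mu(I(\xi,d(\xi)))}{d(\xi)}\dif m(\xi)\lesssim\frac{\|F\|_1}{1-s}.
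\]
This proves \eqref{L1}. By \eqref{HB} we get $C(\theta)\lesssim1/(1-s)$, and we let $s$ decrease to $\max(r(\theta),1/2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
If (ii) holds, then $C(\theta)<\infty$, which gives (i). Lemma \ref{rankone} then yields $R\le2C(\theta)L(\delta)$, which gives (iii). Clearly (iii) implies (iv), and (iv) implies (ii) by Lemma \ref{level}.

Suppose now that (ii) fails. We construct the operator in the last assertion, which shows that (i) fails as well. By Lemmas \ref{level} and \ref{rankone}, there are rank one operators $S_n\in\TT_\theta$ of norm one, all of whose symbols satisfy $\|\varphi\|_\infty\ge n/\tau_n$. For $c\in\ell^1$ put
\[
A(c)=\sum_nc_n\tau_nS_n .
\]
This is a compact operator in $\TT_\theta$, and its $n$-th singular number is at most $\sum_{k\ge n}|c_k|\tau_k\le\tau_n\|c\|_{\ell^1}$.

Let $\mathcal N=\{\varphi\in L^\infty:A_\varphi=0\}$. The natural map $L^\infty/\mathcal N\to\TT_\theta$ is continuous and injective. If every $A(c)$ had a bounded symbol, the resulting linear map $\ell^1\to L^\infty/\mathcal N$ would have a closed graph, and so would be bounded. But it sends the $n$-th unit vector to an element of norm at least $n$. Hence some $A(c)$ with $\|c\|_{\ell^1}=1$ has no bounded symbol.
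\end{proof}

\section{Proofs of Theorems \ref{embed} and \ref{local}}

We measure point evaluations by
\[
\Lambda_p(\lambda)=(1-|\lambda|^2)\sup\{|f(\lambda)|^p:\ f\in K_\theta^p,\ \|f\|_p\le1\}.
\]
For $u>1$, formula \eqref{powers} gives
\[
\|k_\lambda\|_u^u=(1-|\lambda|^2)^{1-u}J_u(\lambda),\qquad J_u(\lambda)=\int|1-\bar a\theta|^u\,Y^{u-2}P_\lambda\dif m .
\]
Let $q'=q/(q-1)$. By the reproducing formula and H\"older's inequality,
\begin{equation}\label{holder}
\Lambda_q(\lambda)\le J_{q'}(\lambda)^{q-1}.
\end{equation}
The map $b_\lambda$ carries $P_\lambda\dif m$ to $m$, and $Y=|b_\lambda+\lambda|$ on $\T$. So the set $\{Y\le t\}$ has $P_\lambda\dif m$-measure $\lesssim t$, and hence
\begin{equation}\label{tail}
\int_{\{Y\le t\}}Y^{q'-2}P_\lambda\dif m\lesssim t^{q'-1},\qquad 1<q'<2 .
\end{equation}

\begin{lem}\label{ratio}
If $\theta$ is not one-component and $1\le p<q<\infty$, then $\Lambda_p/\Lambda_q$ is unbounded in $\D$.
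\end{lem}

\begin{proof}
\emph{The case $p<2$.} If $q\le2$, then $J_{q'}\lesssim M_{q'}\lesssim\delta$, because $Y\le2$. If $q>2$, we split the integral at $Y=\delta$ and use \eqref{tail}, to get
\[
J_{q'}\lesssim\delta^{q'-1}+\delta^{q'-2}M_{q'}\lesssim\delta^{q'-1}.
\]
In both cases \eqref{holder} gives $\Lambda_q\lesssim\delta^{\min(q-1,1)}$.

On the other hand, let $R(\lambda)\ge1/2$. Testing with $f_\lambda$, and using \eqref{value} and Lemma \ref{norms}, we find
\[
\Lambda_p(\lambda)\gtrsim\frac{\delta^p}{M_p(\lambda)}\gtrsim\frac{\delta^{p-1}}{\log(e/\delta)}.
\]
By Lemma \ref{level}, there are such points with $\delta$ arbitrarily small. Since $p-1<\min(q-1,1)$, the ratio is unbounded.

\emph{The case $p\ge2$.} Now $J_p\lesssim\delta$, so testing with $k_\lambda$ gives $\Lambda_p\gtrsim\delta^{p-1}$ everywhere. By \eqref{holder}, it suffices to find, for each $0<\eta<\delta(0)$, a point $\lambda$ with $\delta(\lambda)=\eta$ and $J_{q'}(\lambda)\lesssim\eta$.

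Let $0<\eta'<\eta$. The set $\{\delta>\eta'\}$ has a component not containing $0$. By Lemma \ref{components}, this component contains a point $w$ with $\delta(w)>\eta$. The segment $[0,w]$ contains a point $w'$ with $\delta(w')\le\eta'$. Let $\lambda$ be the first point of $[w',w]$ at which $\delta=\eta$, and put $y=1-|\lambda|$.

By the Schwarz--Pick lemma, the hyperbolic distance from $w'$ to $\lambda$ tends to infinity as $\eta'\to0$. Choose $N$ with $2^{-N(q'-1)}\le\eta$, and then $\eta'$ so small that $2^Ny\le1-|w'|$. The points
\[
\lambda_k=(1-2^ky)\lambda/|\lambda|,\qquad 0\le k\le N,
\]
lie on $[w',\lambda]$. On this segment $\delta\le\eta$ and $|\theta'(z)|\le\eta/(1-|z|)$, so $|\theta(\lambda_k)-a|\le k\eta$. Since $|1-\bar a\theta|=|\theta-a|$ on $\T$ and $1<q'<2$, it follows that
\[
\int|1-\bar a\theta|^{q'}P_{\lambda_k}\dif m\lesssim M_{q'}(\lambda_k)+(k\eta)^{q'}\lesssim(1+k^2)\eta .
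\]
On the set $\{2^{-k}<Y\le2^{1-k}\}$ we have $|\zeta-\lambda_k|\le3\cdot2^ky$, and therefore
\[
Y^{q'-2}P_\lambda\le Y^{q'}/y\lesssim2^{-k(q'-1)}P_{\lambda_k}.
\]
We sum over $0\le k\le N$ and use \eqref{tail} with $t=2^{-N}$. The result is $J_{q'}(\lambda)\lesssim\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
For one-component $\theta$ the two classes coincide, by Aleksandrov's theorem \cite{Al99}. Otherwise, choose $\lambda_n$ with $\Lambda_p(\lambda_n)\ge4^n\Lambda_q(\lambda_n)$ for $n\ge1$. Let $\mu$ be the sum of the masses $2^{-n}(1-|\lambda_n|^2)/\Lambda_q(\lambda_n)$ placed at the points $\lambda_n$.

Then $\int|f|^q\dif\mu\le\|f\|_q^q$ on $K^q_\theta$. Taking $f=k_0$, which is bounded away from zero, we see that $\mu$ is finite, so $\mu\in\CC_q(\theta)$. The $n$-th mass alone makes the supremum of $\int|f|^p\dif\mu$ over the unit ball of $K^p_\theta$ at least $2^n$. Hence $\mu\notin\CC_p(\theta)$.
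\end{proof}

\begin{proof}[Proof of Theorem \ref{local}]
In this proof, constants may also depend on $\theta$ and $\alpha$.

\emph{(a) implies (b).} At $\sigma_\alpha$-almost every $\zeta$ we have $\theta(\zeta)=\alpha$, and so
\[
|f_\lambda(\zeta)|\ge\frac{(1-|\gamma|)\,|\alpha-a|}{|1-\bar\lambda\zeta|^2}.
\]
With $\nu$ as in Lemma \ref{variance}, formula \eqref{powers} yields
\[
\int|f_\lambda|^p\dif\sigma_\alpha\ge(1-|\gamma|)^p\,|\alpha-a|^{p-2}\,\delta\,(1-|\lambda|^2)^{1-2p}\int Y^{2p-2}\dif\nu .
\]
By \eqref{Y} and Lemma \ref{variance},
\[
4\int Y^{2p-2}\dif\nu\ge\int Y^2\dif\nu\ge\Big|1+\bar\lambda\int b_\lambda\dif\nu\Big|^2\ge(1-|\gamma|)^2.
\]
Comparing with Lemma \ref{norms}, we see that (a) gives
\[
(1-|\gamma(\lambda)|)^{p+2}\lesssim|\alpha-\theta(\lambda)|^{2-p}.
\]
Thus $R(\lambda)\to0$ as $\theta(\lambda)\to\alpha$.

\emph{(b) implies (c).} Choose a small open disc $B\ni\alpha$, with boundary orthogonal to $\T$, such that $\theta(0)\notin B$ and $|\gamma|\ge c>0$ on $\theta^{-1}(B)$. Lifting a path in $B\cap\D$ by $\theta$ multiplies its hyperbolic length by at most $1/c$. So every germ of $\theta^{-1}$ at a point of $B\cap\D$ continues along all polygonal paths in this convex set.

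By the monodromy theorem, $\theta^{-1}(B)$ is the disjoint union of the ranges of analytic maps $\psi_n:B\cap\D\to\D\setminus\{0\}$ with $\theta(\psi_n(w))=w$. This identity forces $|\psi_n(w)|\to1$ as $|w|\to1$, so $\psi_n$ extends to $B$ by reflection. On $B\setminus\T$ the extensions are injective and have disjoint ranges. Being open maps that send $B\cap\T$ into $\T$, they have the same properties on $B$.

Put $\zeta_n=\psi_n(\alpha)$. For $\sigma_\alpha$-almost every $\zeta$ we have $\theta(t\zeta)\to\alpha$ as $t\to1$. Then $t\zeta$ eventually stays in the range of a single $\psi_n$, and $\zeta=\lim\psi_n(\theta(t\zeta))=\zeta_n$. So $\sigma_\alpha$ is carried by the points $\zeta_n$.

The inverse of $\psi_n$ continues $\theta$ analytically near $\zeta_n$. Comparing residues in \eqref{clark}, we find that the mass at $\zeta_n$ is $w_n=1/|\theta'(\zeta_n)|=|\psi_n'(\alpha)|$. By Koebe's theorem, $\psi_n(B)$ contains a disc about $\zeta_n$ of radius $\gtrsim w_n$. This gives the first bound in (c).

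For the second, let
\[
H_n(z)=\sum_{k\ne n}w_k\frac{\zeta_k+z}{\zeta_k-z}.
\]
Comparing the constant terms of the Laurent expansions of \eqref{clark} at $\zeta_n$ gives
\[
H_n(\zeta_n)-w_n+ic_\alpha=-1+\alpha\frac{\theta''(\zeta_n)}{\theta'(\zeta_n)^2}=-1-\alpha\frac{\psi_n''(\alpha)}{\psi_n'(\alpha)}.
\]
The right side is bounded in $n$, by Bieberbach's inequality. Since $\sigma_\alpha$ is finite and
\begin{equation}\label{regular}
H_n(\zeta_n)=\sum_{k\ne n}w_k+2\zeta_n\sum_{k\ne n}\frac{w_k}{\zeta_k-\zeta_n},
\end{equation}
the second bound follows.

\emph{(c) implies (a).} Choose $\kappa>0$ such that the discs $D(\zeta_n,2\kappa w_n)$ are disjoint and have radii at most one. Let $z\in D(\zeta_n,\kappa w_n)$. For $k\ne n$ and $\eta\in I(\zeta_k,\kappa w_k)$ we have $\kappa w_n\le|\eta-z|\le2|\zeta_k-z|$. Hence
\[
|H_n'(z)|\le\sum_{k\ne n}\frac{2w_k}{|\zeta_k-z|^2}\lesssim\int_{|\eta-z|\ge\kappa w_n}\frac{\dif m(\eta)}{|\eta-z|^2}\lesssim\frac1{w_n}.
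\]
Together with \eqref{regular}, this shows that $H_n$ is bounded on $D(\zeta_n,\kappa w_n)$, uniformly in $n$.

For $0<\kappa'\le\kappa$, the remaining term $w_n(\zeta_n+z)/(\zeta_n-z)$ has modulus at least $1/\kappa'$ on $D(\zeta_n,\kappa'w_n)$. So we can fix $\kappa'$ such that $|H|\ge3$ on $\D\cap D(\zeta_n,\kappa'w_n)$ for all $n$. On these sets $|\theta|=|H-1|/|H+1|\ge1/2$. By Lemma \ref{pointwise}, each $f\in K^p_\theta$ is analytic at every $\zeta_n$, and
\[
\sum_nw_n|f(\zeta_n)|^p\lesssim\sum_n\int_{I(\zeta_n,\kappa'w_n)}G_f^p\dif m\lesssim\|f\|_p^p .
\]
This is (a).

Finally, by the compactness of $\T$, condition (b) holds for every $\alpha$ exactly when condition (iv) of Theorem \ref{main} holds.
\end{proof}

\end{document}
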